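# The Balmer spectrum of the small quantum group via the linkage principle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof that the Balmer spectrum of the stable category of the small quantum group is the projectivized nilpotent cone, in every Dynkin type. This implies the theorem of Negron and Pevtsova that the spectrum is covered birationally by the Springer resolution. It also removes the conjectural hypothesis they need outside type $A$. The proof rests on the fact that tensoring with a Rickard idempotent preserves blocks.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $0$. Let $G$ be an almost simple group over $k$, with Lie algebra $\mathfrak g$, nilpotent cone $\mathcal N$, Springer resolution $\kappa:\widetilde{\mathcal N}\to\mathcal N$ and Coxeter number $h$. Let $q\in k$ be a root of unity of odd order $l>h$, with $3\nmid l$ in type $G_2$. These are the hypotheses of [NP].

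Let $u(G_q)$ be the braided small quantum group of [NP], recalled in §7. Its cohomology ring is $k[\mathcal N]$. So each finite-dimensional module $M$ has a cohomological support $\operatorname{supp}M\subseteq\mathbb P(\mathcal N)$, and there is Balmer's comparison map
$$\rho:\operatorname{Spc}(\operatorname{stab}u(G_q))\longrightarrow \mathbb P(\mathcal N)=\operatorname{Proj}k[\mathcal N].$$

**Previous results.** Negron and Pevtsova [NP] proved the Corollary below in type $A$. In the other types they proved it assuming a conjecture on the small quantum Borel. They showed that $\rho$ is a homeomorphism in type $A_1$, and predicted this in general. Their proof constructs a sheaf-valued enhancement of the derived category on the half-quantum flag variety (see also [NP3]). It then compares supports using a formality theorem, and applies the hypersurface support theory of [NP1, NP2].

Boe, Kujawa and Nakano [BKN] treat Lusztig's big quantum group, and list the tensor product property for the small one as open. Results for the Borel in all types are stated in [BKN, NVY], and their status is discussed in [NP]. Compatibility of support with restriction to the Borel is known for modules that lift to the big quantum group; see [BKN] and Coulembier's recent proof [Co]. We use none of these results.

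**What is new.** Write $\langle M\rangle$ for the thick subcategory of the stable category generated by all $V\otimes M$ with $V$ finite-dimensional. In the braided case this is the thick tensor ideal generated by $M$.

**Theorem.** *Let $G$ be of any type, and let $M,N\in\operatorname{stab}u(G_q)$.*

1. *$N\in\langle M\rangle$ if and only if $\operatorname{supp}N\subseteq\operatorname{supp}M$.*
2. *$\operatorname{supp}(N\otimes M)=\operatorname{supp}N\cap\operatorname{supp}M$.*
3. *$\rho$ is a homeomorphism.*

**Corollary** (the main theorem of [NP], now unconditional in all types). *There is a continuous surjection $\varphi:\mathbb P(\widetilde{\mathcal N})\to\operatorname{Spc}(\operatorname{stab}u(G_q))$ with $\rho\circ\varphi=\mathbb P(\kappa)$. It restricts to a homeomorphism from $\mathbb P(\widetilde{\mathcal N})_{\rm reg}$ onto the dense open subset $\rho^{-1}(\mathbb P(\mathcal N)_{\rm reg})$.*

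*Proof.* Put $\varphi=\rho^{-1}\circ\mathbb P(\kappa)$. The morphism $\mathbb P(\kappa)$ is surjective, and it is an isomorphism over the dense open regular locus. ∎

Since $\rho$ is injective, $\varphi$ agrees with the map of [NP] whenever the latter is defined.

**The method.** Let $\mathbf f$ be the Rickard idempotent that kills $\langle M\rangle$. Tensoring with $\mathbf f$ preserves blocks, for a formal reason. By the linkage principle, a module over the Borel with the corresponding property is detected by its Tate cohomology alone (§5). The cohomology ring of the Borel is a polynomial ring, so the usual residue field argument applies. A degree count carries the conclusion back from the Borel (§4). Beyond the classical facts in §2, the proof uses only long exact sequences and elementary properties of weights.

The use of idempotent modules and field extensions follows [Ri, BCR]. The residue field argument goes back to Hopkins and Neeman, and our version is close to [DS]. The filtration in Proposition 6 is the one behind Jantzen's translation functors [Ja, II.7]. Reduction to conjugates of the Borel is also the strategy of [NP].

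## 2. Notation and standard facts

Let $P\supseteq Q$ be the weight and root lattices, $W$ the Weyl group, and $\alpha_i$, $s_i$, $\omega_i$ the simple roots, simple reflections and fundamental weights. Normalize the invariant form so that short roots have square length $2$. Put $\delta=\sum_i\omega_i$, $w\cdot\lambda=w(\lambda+\delta)-\delta$ and $\omega_i^*=-w_0\omega_i$. Write
$$\lambda\sim\mu\quad\text{if}\quad \mu+\delta\in W(\lambda+\delta)+lP .$$

Until §7 we work with Lusztig's small quantum group $u$, generated by $E_i,F_i,K_i$ with $K_i^l=1$. No braiding is needed. Let $b$ be the Hopf subalgebra generated by the $F_i,K_i$, and $u^+$ the subalgebra generated by the $E_i$.

For a finite-dimensional Hopf algebra, $\operatorname{Stab}$ is the stable category of all modules and $\operatorname{stab}$ that of finite-dimensional modules. We write $D^b$ for the bounded derived category of finite-dimensional modules, and view its objects in $\operatorname{stab}$ through the monoidal quotient functor. Graded stable maps are denoted $\underline{\operatorname{Hom}}^*$, and $\hat H^*(b,-)=\underline{\operatorname{Hom}}_b^*(k,-)$. An object $A$ of $\operatorname{Stab}$ is zero if $\underline{\operatorname{Hom}}^*(L,A)=0$ for every simple $L$.

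The functor $\operatorname{coind}=\operatorname{Hom}_b(u,-)$ is exact and right adjoint to restriction, also on stable categories. For a $u$-module $A$ and a $b$-module $B$ we have the tensor identities
$$\operatorname{coind}(B\otimes A)\cong\operatorname{coind}(B)\otimes A,\qquad \operatorname{coind}(A\otimes B)\cong A\otimes\operatorname{coind}(B).$$

We use four classical facts.

**(F1) Simple modules and linkage** [Lu; AW; AJS, §6]. The simple $b$-modules are the characters $k_\lambda$, and the simple $u$-modules are the highest weight modules $L(\lambda)$, for $\lambda\in P/lP$. If $L(\lambda)$ and $L(\mu)$ lie in the same block, then $\lambda\sim\mu$.

The module $L(\omega_i)$ lifts to Lusztig's big quantum group. Its weights $\nu\in P$ form a $W$-invariant multiset with $|\nu|\le|\omega_i|$, in which $\omega_i$ occurs once. Its left and right duals are $L(\omega_i^*)$.

**(F2) Cohomology** [GK; BNPP, Theorem 1.2.4]. There is a $G$-equivariant algebra isomorphism $R:=H^*(u,k)\cong k[\mathcal N]$, with $R^2=\mathfrak g^*$. Also $H^*(b,k)\cong k[\mathfrak n]$, where $\mathfrak n$ is the nilradical of a Borel subalgebra, and restriction from $u$ to $b$ is restriction of functions. The $Q$-grading of $u$ induces a grading of $R$ with weights in $lQ$. For finite-dimensional $M,N$, the $R$-module $\operatorname{Ext}_u^*(M,N)$ is finitely generated.

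**(F3) Conjugation** [AG; DL; see also DEN, §2]. For each $g\in G(k)$ there is a $k$-linear tensor autoequivalence of the category of $u$-modules that induces the action of $g$ on $R$.

We recall the construction, taking $G$ simply connected. The quantum function algebra $\mathcal O_q(G)$ is faithfully flat over its central Hopf subalgebra $\mathcal O(G)$, with fibre $u^*$ [DL]. By [Ta], $u$-modules are therefore monoidally equivalent to $\mathcal O(G)$-modules in $\mathcal O_q(G)$-comodules. The group $G$ acts on the latter category by translation. On $R\cong(R\otimes\mathcal O(G))^G$ this gives the usual action.

**(F4) Finite localization** [Ne; Ri]. Let $\mathcal J\subseteq\operatorname{stab}u$ be thick, and let $\mathcal L\subseteq\operatorname{Stab}u$ be the localizing subcategory it generates. Then $\mathcal L\cap\operatorname{stab}u=\mathcal J$. Every $A$ lies in a unique *localization triangle* $A'\to A\to A''$, with $A'\in\mathcal L$ and $A''\in\mathcal J^\perp=\mathcal L^\perp$.

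## 3. Koszul objects

A homogeneous $\zeta\in R$ acts on an object $A$ as $A\otimes\zeta$. This makes sense in the derived and stable categories of both $u$ and $b$, and all morphisms commute with the action.

Let $S$ be the sum of the simple $u$-modules. For $M\in D^b(u)$ put
$$\operatorname{supp}M=\operatorname{Supp}_R\operatorname{Ext}^*_u(M,M)=\operatorname{Supp}_R\operatorname{Ext}^*_u(S,M)\subseteq\mathbb P(\mathcal N).$$
The two sets agree because $R$ acts on $\operatorname{Ext}^*_u(S,M)$ through $\operatorname{Ext}^*_u(M,M)$, and $M\in\operatorname{thick}(S)$. By finite generation, $\operatorname{supp}M=\emptyset$ if and only if $M$ is stably zero.

For $\zeta\in R^d$, define $C(\zeta)\in D^b(u)$ by the triangle
$$\Sigma^{-d}k\xrightarrow{\ \zeta\ }k\xrightarrow{\ \iota\ }C(\zeta)\longrightarrow\Sigma^{1-d}k .$$
The long exact sequence for $\operatorname{Ext}_u^*(S,-)$ and Nakayama's lemma give
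$$\operatorname{supp}(M\otimes C(\zeta))=\operatorname{supp}M\cap V(\zeta).\tag{1}$$
Put $C(\zeta_1,\dots,\zeta_n)=C(\zeta_1)\otimes\dots\otimes C(\zeta_n)$. This object lies in $\operatorname{thick}(k)$ and receives a map $\iota$ from $k$.

**Lemma 1.** *Let $\zeta_1,\dots,\zeta_n\in R^2$ be nonzero and let $C=C(\zeta_1,\dots,\zeta_n)$. Each $\zeta_i$ acts as zero on $C$, and hence on every $A\otimes C$.*

*Proof.* Since $R$ is a domain, $H^*(u,C(\zeta_j))=R/(\zeta_j)$, which lies in even degrees. A map $C(\zeta_j)\to\Sigma^2C(\zeta_j)$ that vanishes on $\iota$ factors through an element of $H^3(u,C(\zeta_j))=0$. So maps of degree two are determined by their composites with $\iota$.

For $\eta\in R^2$, both $C(\zeta_j)\otimes\eta$ and $\eta\otimes C(\zeta_j)$ have composite $\iota\eta$. Hence they are equal, and they vanish for $\eta=\zeta_j$. In $C\otimes\zeta_i$ we can therefore move $\zeta_i$ to the left until it meets the factor $C(\zeta_i)$, which it kills. ∎

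For a subspace $U\subseteq\mathfrak g$, let $C_U=C(\zeta_1,\dots,\zeta_n)$, where the $\zeta_i$ form a basis of $U^\perp\subseteq\mathfrak g^*$. If $C'_U$ comes from another basis, Lemma 1 shows that $C_U$ is a summand of $C_U\otimes C'_U\in\operatorname{thick}(C_U')$. So the vanishing of $A\otimes C_U$ does not depend on the basis.

By (1), $C_U$ is stably zero when $U\cap\mathcal N=\{0\}$. Also by (1), for a line $x\subseteq\mathcal N$ and $M\in\operatorname{stab}u$,
$$x\in\operatorname{supp}M\iff M\otimes C_x\neq0\ \text{ in }\operatorname{stab}u.\tag{2}$$

**Lemma 2.** *Let $A\neq0$ in $\operatorname{Stab}u$. After extending scalars to some algebraically closed field, there is a line $x\subseteq\mathcal N$ with $A\otimes C_x\ne0$.*

*Proof.* Consider the pairs of an algebraically closed extension $k'$ and a subspace $U\subseteq\mathfrak g_{k'}$ with $A_{k'}\otimes C_U\neq0$. One such pair is $(k,\mathfrak g)$. Choose one with $\dim U$ minimal, and rename its field $k$. Since $U\cap\mathcal N\ne\{0\}$, it suffices to exclude $\dim U\ge2$.

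Suppose $s,t\in\mathfrak g^*$ are linearly independent on $U$. By minimality, $t$ and $s-ct$ act invertibly on $(A\otimes C_U)_{k'}$, for every extension $k'$ and every $c\in k'$. Let $T=s/t$, an operator on $H=\underline{\operatorname{Hom}}_u^*(S,A\otimes C_U)\neq0$. Then $T-c$ is always bijective on $H\otimes_kk'$.

Letting $c$ range over $k$ shows that $H$ is a vector space over the rational function field $k(T)$. Now take $k'=\overline{k(T)}$ and $c=T$. The image of $T\otimes1-1\otimes c$ is killed by the surjection $H\otimes_kk'\to H\otimes_{k(T)}k'\neq0$. This contradicts bijectivity. ∎

## 4. Restriction to the Borel

**Lemma 3.** *If a $u$-module $A$ is projective over $b$, then $A\otimes C_{\mathfrak n}=0$ in $\operatorname{Stab}u$.*

*Proof.* Grade the Hopf algebra $u$ by $\deg F_i=1$, $\deg K_i=0$, $\deg E_i=-1$. Ext groups between graded modules acquire an internal grading, in which a map has degree $m$ if it raises degrees by $m$. The kernel $\mathfrak n^\perp$ of $R^2\to H^2(b,k)$ has a homogeneous basis. So we may take $C=C_{\mathfrak n}$ to be a complex of graded modules.

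Since $b$ lies in degrees $\ge0$, the ring $R/(\mathfrak n^\perp)=H^*(b,k)$ lies in internal degrees $\le0$. For a graded simple module $L$, Lemma 1 and (F2) show that $\operatorname{Ext}^*_u(L\otimes C,C)$ is finitely generated over this ring. Its internal degrees are therefore bounded above. Up to shift there are only finitely many graded simple modules. By induction on length, there is thus an $n\geq 1$ such that
$$\operatorname{Ext}_u^*(V\otimes C,C)_0=0\tag{3}$$
for every finite-dimensional graded module $V$ concentrated in degrees $\ge n$.

The module $Z=\operatorname{coind}k\cong(u^+)^*$ lies in degrees $\ge0$, and $Z_0$ is a trivial submodule. So $J=Z/k$ lies in degrees $\ge1$. Let $\xi:\Sigma^{-1}J\to k$ be the connecting map, which has internal degree $0$. Applying (3) to $V=J^{\otimes n}$ gives $\xi^{\otimes n}\otimes C=0$.

On the other hand, $A\otimes Z\cong\operatorname{coind}(A|_b)$ is projective, so $A\otimes\xi$ is a stable isomorphism. The map $A\otimes\xi^{\otimes n}$ is a composite of maps $(A\otimes\xi)\otimes(\Sigma^{-1}J)^{\otimes j}$, so it is a stable isomorphism too. Thus $A\otimes\xi^{\otimes n}\otimes C$ is both zero and invertible, and its target $A\otimes C$ is zero. ∎

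## 5. Block-preserving modules

Call $A\in\operatorname{Stab}b$ **block-preserving** if
$$\underline{\operatorname{Hom}}_b^*(L(\lambda),\,k_\mu\otimes A)=0\qquad\text{whenever }\lambda\not\sim\mu .$$
These objects form a localizing subcategory of $\operatorname{Stab}b$.

Fix $M\in\operatorname{stab}u$ and apply (F4) to $\mathcal J=\langle M\rangle=\operatorname{thick}(S\otimes M)$. Let
$$\mathbf e\to k\to\mathbf f$$
be the localization triangle of $k$. For finite-dimensional $V$, the functor $V\otimes-$ preserves $\mathcal L$, and by duality it preserves $\mathcal L^\perp$. For $C\in\operatorname{thick}(k)$, the functor $-\otimes C$ preserves every thick subcategory. So
$$V\otimes\mathbf e\otimes C\to V\otimes C\to V\otimes\mathbf f\otimes C$$
is the localization triangle of $V\otimes C$. In particular,
$$V\otimes\mathbf f\otimes C=0\iff V\otimes C\in\langle M\rangle.\tag{4}$$

**Lemma 4.** *The restrictions of $k$ and $\mathbf f$ to $b$ are block-preserving.*

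*Proof.* Put $Z(\mu)=\operatorname{coind}k_\mu$. For any $u$-module $A$,
$$\underline{\operatorname{Hom}}_b^*(L(\lambda),k_\mu\otimes A)=\underline{\operatorname{Hom}}_u^*(L(\lambda),Z(\mu)\otimes A).$$
By linkage, it suffices to show that $Z(\mu)$ and $Z(\mu)\otimes\mathbf f$ lie, stably, in the block of $L(\mu)$.

As a $b$-module, $L(\lambda)$ has head $k_\lambda$. By adjunction $Z(\mu)$ has simple socle $L(\mu)$, so it lies in that block. Now project the triangle
$$Z(\mu)\otimes\mathbf e\to Z(\mu)\to Z(\mu)\otimes\mathbf f$$
to any other block. The middle term becomes zero, so the outer terms become isomorphic up to a shift. One lies in $\mathcal L$ and the other in $\mathcal L^\perp$, so both vanish. ∎

**Lemma 5.** *Fix $i$ and put $\sigma=\delta-\omega_i$.*

*(a) If $\tau\in W\delta+lP$ and $|\tau-\sigma|\le|\omega_i|$, then $\tau\in\{\delta,s_i\delta\}$.*

*(b) $\delta+\omega_i^*\notin W\sigma+lP$.*

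*Proof.* For every root $\alpha$ and every $w\in W$,
$$0<|\langle w\delta,\alpha^\vee\rangle|\le h-1\le l-2.\tag{5}$$

(a) By (5), $\tau$ is orthogonal to no root. So $\tau=w(\delta+\eta)$ with $w\in W$ and $\eta$ dominant. The weight $\sigma$ is dominant with stabilizer $\{1,s_i\}$. Hence $(\tau,\sigma)\le(\delta+\eta,\sigma)$, with equality only for $w\in\{1,s_i\}$. It follows that
$$|\tau-\sigma|\ \ge\ |\delta+\eta-\sigma|\ =\ |\omega_i+\eta|\ \ge\ |\omega_i|.$$
Equality throughout forces $w\in\{1,s_i\}$ and $\eta=0$.

(b) Suppose $\delta+\omega_i^*=w\sigma+l\gamma$ with $\gamma\in P$. Then (a) applies to $\tau=w^{-1}(\delta-l\gamma)=\sigma-w^{-1}\omega_i^*$. Replacing $w$ by $ws_i$ if necessary, we get $\tau=\delta$, that is, $w\delta=\delta-l\gamma$. Pairing with the simple coroots and using (5) gives $\gamma=0$. So $w=1$ and $\omega_i^*=-\omega_i$, which is absurd. ∎

**Proposition 6.** *If $A$ is block-preserving and $\hat H^*(b,A)=0$, then $A=0$ in $\operatorname{Stab}b$.*

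*Proof.* Let $\Lambda$ be the set of $\mu\in P$ with $\hat H^*(b,k_\mu\otimes A)=0$. The characters are all the simple $b$-modules, so it suffices to show $\Lambda=P$. The set $\Lambda$ is stable under translation by $lP$ and contains $0$. Taking $\lambda=0$ in the definition of block-preserving shows that it contains every $\mu\not\sim0$. It remains to prove that
$$w\cdot0\in\Lambda\ \Longrightarrow\ ws_i\cdot0\in\Lambda.$$

Put $\sigma=\delta-\omega_i$ and $\mu=w\sigma-\delta$. Lemma 5(b) says that $\omega_i^*\not\sim\mu$. Hence
$$\hat H^*(b,\,L(\omega_i)\otimes k_\mu\otimes A)=\underline{\operatorname{Hom}}_b^*(L(\omega_i^*),k_\mu\otimes A)=0.\tag{6}$$
The $b$-module $L(\omega_i)\otimes k_\mu$ has a filtration with one-dimensional quotients. By $W$-invariance, their weights are $w(\sigma+\nu)-\delta$, where $\nu$ runs through the weights of $L(\omega_i)$ with multiplicity.

By Lemma 5(a), such a weight is linked to $0$ only for $\nu=\omega_i$ and $\nu=s_i\omega_i$. Each of these occurs once, and they give $w\cdot0$ and $ws_i\cdot0$. So $\hat H^*(b,-\otimes A)$ vanishes on every quotient of the filtration except possibly one, of weight $ws_i\cdot0$. By (6) and the long exact sequences, it vanishes on that quotient too. ∎

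Now let $x\subseteq\mathfrak n$ be a line. Choose $\zeta_1,\dots,\zeta_m\in\mathfrak g^*$ whose restrictions to $\mathfrak n$ form a basis of $(\mathfrak n/x)^*$, and put $D=C(\zeta_1,\dots,\zeta_m)$. We may take
$$C_x=D\otimes C_{\mathfrak n}.\tag{7}$$

**Proposition 7.** *If $A$ is block-preserving, then $A\otimes D$ is a direct sum of shifts of $D$ in $\operatorname{Stab}b$.*

*Proof.* Choose $t\in\mathfrak g^*$ that is nonzero on $x$. Then $D\otimes C(t)\otimes C_{\mathfrak n}=C_{\{0\}}$ is stably zero. Since $\mathfrak n^\perp$ restricts to zero on $b$, the object $k$ is a summand of $C_{\mathfrak n}|_b$. So $D\otimes C(t)=0$ in $\operatorname{Stab}b$. Thus $t$ acts invertibly on $D$ and on $A\otimes D$.

The $\zeta_j$ form a regular sequence in $k[\mathfrak n]$, so $H^*(b,D)=k[t]\,\iota$. Tate cohomology agrees with ordinary cohomology in high degrees, so $\hat H^*(b,D)=k[t^{\pm1}]\,\iota$.

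Every graded $k[t^{\pm1}]$-module is free. Choose a homogeneous basis $a_r:\Sigma^{n_r}k\to A\otimes D$ of $\hat H^*(b,A\otimes D)$. By Lemma 1 each $\zeta_j$ acts as zero on the target. Hence $a_r$ extends along $\iota$, one cone at a time, to a map $\Sigma^{n_r}D\to A\otimes D$. The resulting map
$$\bigoplus_r\Sigma^{n_r}D\longrightarrow A\otimes D$$
is an isomorphism on $\hat H^*(b,-)$.

The source is block-preserving because $D\in\operatorname{thick}(k)$ (Lemma 4). The target is block-preserving because $A\otimes D\in\operatorname{thick}(A)$. So the cone is block-preserving and has zero Tate cohomology. By Proposition 6 it is zero. ∎

## 6. The theorem for Lusztig's small quantum group

**Proposition 8.** *For $M,N\in\operatorname{stab}u$, we have $N\in\langle M\rangle$ if and only if $\operatorname{supp}N\subseteq\operatorname{supp}M$.*

*Proof.* The ring $R$ acts on $V\otimes M$ through $M$, and the objects supported in a given set form a thick subcategory. This gives "only if".

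Conversely, suppose $\operatorname{supp}N\subseteq\operatorname{supp}M$ but $N\notin\langle M\rangle$. Let $\mathbf f$ be as in §5. By (4), $M\otimes\mathbf f=0$ and $N\otimes\mathbf f\ne0$.

Extension of scalars preserves the inclusion of supports. It also preserves the localization triangle of $k$, because $\langle M\rangle=\operatorname{thick}(S\otimes M)$ and $S$ remains the sum of the simple modules. So by Lemma 2 we may assume that
$$N\otimes\mathbf f\otimes C_x\neq0$$
for some line $x\subseteq\mathcal N$. By (4), $N\otimes C_x\ne0$. By (2), $x\in\operatorname{supp}N\subseteq\operatorname{supp}M$. We conclude that
$$M\otimes C_x\ne0\qquad\text{and}\qquad\mathbf f\otimes C_x\neq0 .$$

Choose $g\in G(k)$ with $gx\subseteq\mathfrak n$. The autoequivalence in (F3) carries $C_x$ to $C_{gx}$, and it carries the object $\mathbf f$ attached to $M$ to the one attached to $gM$. So we may assume $x\subseteq\mathfrak n$.

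By (7) and Lemma 3, both $M\otimes D$ and $\mathbf f\otimes D$ are nonzero in $\operatorname{Stab}b$. By Lemma 4 and Proposition 7, some shift of $D$ is then a summand of $\mathbf f\otimes D$ in $\operatorname{Stab}b$. So a shift of $M\otimes D\neq0$ is a summand of $M\otimes\mathbf f\otimes D=0$. This is a contradiction. ∎

## 7. Proof of the Theorem

Let $X$ be the character lattice of $G$, and let $Y=\{\mu\in X:(\mu,X)\subseteq l\mathbb Z\}$. Then $lQ\subseteq Y\subseteq lP$. A $u(G_q)$-module is a $u$-module with an $X/Y$-grading, such that $E_i$ and $F_i$ have degrees $\alpha_i$ and $-\alpha_i$, and $K_i$ acts by $q^{(\alpha_i,\lambda)}$ in degree $\lambda$. These modules form a braided tensor category.

Let $\pi^*$ be the tensor functor that forgets the grading. It has an exact two-sided adjoint $\pi_*$, where $(\pi_*V)_\lambda$ is the subspace of $V$ on which each $K_i$ acts by $q^{(\alpha_i,\lambda)}$. Both functors therefore preserve projectives and pass to the stable categories. Directly from the definition,
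$$\pi_*(V\otimes\pi^*M)\cong\pi_*V\otimes M,\qquad \pi_*\pi^*N\cong\bigoplus_{y\in(X\cap lP)/Y}k_y\otimes N.\tag{8}$$

In particular $\pi^*$ is injective on Ext groups. The image of $H^*(u(G_q),k)$ in $R$ is the part with weights in $Y$. This is all of $R$, by (F2). Hence $\operatorname{supp}M=\operatorname{supp}\pi^*M$, since both are cut out by the annihilator of $\mathrm{id}_M$. So the objects $C(\zeta)$ are defined over $u(G_q)$, and formula (1) holds there.

**Part 1.** "Only if" follows as in Proposition 8. Suppose $\operatorname{supp}N\subseteq\operatorname{supp}M$. Then $\pi^*N\in\langle\pi^*M\rangle$ by Proposition 8. By (8), $\pi_*\pi^*N$ lies in $\langle M\rangle$ and has $N$ as a summand.

**Part 2.** Choose homogeneous $\zeta_1,\dots,\zeta_n\in R$ with $\operatorname{supp}M=V(\zeta_1,\dots,\zeta_n)$, and put $C=C(\zeta_1,\dots,\zeta_n)$. By formula (1) and Part 1,
$$\langle M\rangle=\langle C\rangle.\tag{9}$$
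The category is braided, so $\langle N\otimes M\rangle=\langle N\otimes C\rangle$. Hence
$$\operatorname{supp}(N\otimes M)=\operatorname{supp}(N\otimes C)=\operatorname{supp}N\cap\operatorname{supp}M.$$

**Part 3.** For a prime thick tensor ideal $\mathcal P$, the point $\rho(\mathcal P)$ is by definition the homogeneous prime of $R$ whose homogeneous elements are the $\zeta$ with $C(\zeta)\notin\mathcal P$ [Ba, §5]. It is not the irrelevant ideal, because $C_{\{0\}}=0$ lies in $\mathcal P$. With $M$ and the $\zeta_j$ as above, (9) and primality give
$$M\notin\mathcal P\iff C(\zeta_j)\notin\mathcal P\ \text{ for all }j\iff\rho(\mathcal P)\in\operatorname{supp}M.\tag{10}$$
So $\rho(\mathcal P)$ determines $\mathcal P$, and $\rho$ is injective.

For any $\mathfrak p\in\mathbb P(\mathcal N)$, the subcategory $\{M:\mathfrak p\notin\operatorname{supp}M\}$ is a prime thick tensor ideal by Part 2. It maps to $\mathfrak p$ by formula (1). So $\rho$ is bijective.

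Finally, the sets $\{\mathcal P:M\notin\mathcal P\}$ form a basis of closed subsets of the Balmer spectrum. By (10), $\rho$ maps them onto the sets $\operatorname{supp}M$. By formula (1), these are exactly the closed subsets of $\mathbb P(\mathcal N)$. So $\rho$ is a homeomorphism. ∎
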